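\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lie}{Lie}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\begin{document}
\title[Bloch's principle and the Kobayashi metric]{Bloch's principle in the whole disk and the Kobayashi metric of hyperplane complements}
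\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32Q45; Secondary 30D35, 32H30, 12H05}
\keywords{holomorphic curve, Bloch's principle, semi-abelian variety, hyperplane arrangement, Kobayashi--Royden pseudometric}

\begin{abstract}
We prove a form of Bloch's principle for subvarieties of semi-abelian varieties which holds in the whole unit disk and has no exceptional set. It follows that a tangent vector to such a subvariety has Kobayashi--Royden length zero if and only if it is tangent to an entire curve. This answers a question of Yamanoi in full. We also determine the Kobayashi--Royden pseudometric of the complement of an arbitrary finite union of hyperplanes in projective space. At every point and in every direction it equals an explicit elementary expression, up to a factor that depends only on the number of hyperplanes.
\end{abstract}
\maketitle

\section{Introduction}

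Picard's theorem has two counterparts for functions in the unit disk that omit $0$ and $1$. By Montel's theorem they form a normal family. By the sharp form of Landau's theorem, the largest possible value of $|f'(0)|$ is known in terms of $f(0)$; in other words, the size of the Poincar\'e metric of $\C\setminus\{0,1\}$ is known.

Bloch \cite{Blo26} maintained that every theorem on entire functions has such counterparts. He worked on two generalizations of Picard's theorem. The first is Borel's theorem \cite{Bor97} on entire curves that omit hyperplanes. The second was begun by Bloch himself \cite{Blo26b} and completed by Ochiai, Kawamata and Noguchi; see \cite{Nog81,NW14}. It says that the Zariski closure of an entire curve in a semi-abelian variety is a translate of a semi-abelian subvariety. In this paper we prove a Montel theorem for the second statement, and a sharp Landau theorem for the first.

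Let $D(w,r)$ be the open disk with center $w$ and radius $r$, and put $D(r)=D(0,r)$, $\D=D(1)$. A \emph{unit} is a holomorphic function without zeros. Consider a sequence of $p$-tuples of units on $\D$ with
\begin{equation}\label{eq:sum}
f_{1,n}+\dots+f_{p,n}=0 .
\end{equation}
Following \cite{Ere96b}, a set $J$ of indices is a \emph{$C$-class} on a region if, for some $k\in J$, the quotients $f_{j,n}/f_{k,n}$, $j\in J$, are locally bounded there and their sum tends to zero locally uniformly.

Cartan \cite{Car28} showed that, along a subsequence, there are either two disjoint $C$-classes on $\D$ or one that contains every index. He expected a partition into $C$-classes on $\D$, but Eremenko \cite{Ere96a} found counterexamples for $p\ge5$. Recently Eremenko, Xu and Zhang \cite{EXZ26} proved that a partition does exist on a smaller disk, whose radius depends only on $p$.

The general case was taken up by Yamanoi \cite{Yam19,Yam26}. Given a sequence of disks $f_n$ in a subvariety $X$ of a semi-abelian variety, he finds a subgroup $B$ such that a subsequence converges modulo $B$ and approaches the $B$-invariant part of a compactification of $X$ \cite[Theorem~1.2]{Yam26}. The approach holds outside exceptional disks, which vary with $n$ and have small total radius.

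Thus each of the two recent results gives up part of the disk. Our first theorem gives up none. Let $A$ be a semi-abelian variety, written additively. Fix a Hermitian inner product on $V=\Lie A$, and let $\dist$ be the resulting translation-invariant distance on $A$.

\begin{thm}[Whole disk theorem]\label{thm:main}
Let $X\subset A$ be a closed algebraic subset and let $f_n:\D\to X$ be holomorphic maps. After passage to a subsequence there is a semi-abelian subvariety $B\subset A$, with quotient map $\varpi:A\to A/B$, such that:
\begin{enumerate}
\item $\varpi(f_n-f_n(0))$ converges locally uniformly in $\D$ to a holomorphic map $g$;
\item $\dist(f_n(w)+a,X)\to0$ uniformly on compact subsets of
\[
\{(z,w,a)\in\D\times\D\times A:\ \varpi(a)=g(z)-g(w)\}.
\]
\end{enumerate}
In particular, $\dist(f_n(w)+b,X)\to0$ locally uniformly for $(w,b)\in\D\times B$.
\end{thm}

For an entire curve $f$ and $f_n(z)=f(nz)$ this gives $f(\C)\subset f(0)+B\subset X$, which is the theorem of Bloch, Ochiai, Kawamata and Noguchi.

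The absence of an exceptional set matters when the base point is prescribed. The Kobayashi--Royden pseudometric \cite{Roy71} is
\[
\kappa_X(x;v)=\inf\{1/t:\ t>0,\ f:\D\to X\text{ holomorphic},\ f(0)=x,\ f'(0)=tv\},
\]
where $\inf\emptyset=\infty$. Yamanoi proved that on a subvariety of an abelian variety every vector of length zero is tangent to an entire curve, and asked about the semi-abelian case \cite[Theorem~1.5 and Remark~14.4]{Yam26}. Smooth subvarieties of $(\C^*)^N$ were treated in \cite{EXZ26}. We obtain the complete answer, with no assumption of smoothness.

\begin{cor}\label{cor:zero}
Let $X\subset A$ be a closed algebraic subset, $x\in X$ and $v\in V$. Then
\[
\kappa_X(x;v)=0\quad\Longleftrightarrow\quad x+\exp(\C v)\subset X .
\]
Such pairs form a closed algebraic subset of $X\times V$, and $\kappa_X$ has a positive lower bound on each compact subset of its complement.
\end{cor}

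For Borel's equation, Theorem~\ref{thm:main} shows what remains true of Cartan's conjecture in the whole disk. In \cite[Theorem~1.7]{Yam26} the following statement is proved outside exceptional disks.

\begin{cor}\label{cor:cartan}
Every sequence \eqref{eq:sum} has a subsequence with disjoint $C$-classes on $\D$ such that, for every index $j$ outside these classes,
\[
|f_{j,n}|\big/\max_k|f_{k,n}|\longrightarrow0\quad\text{locally uniformly in }\D .
\]
\end{cor}

We turn to Landau's theorem. Its analogue asks for the size of $\kappa_X$ when $X$ is a complement of hyperplanes. Kiernan and Kobayashi \cite{KK73} deduced from Cartan's work that $\kappa_X$ is positive away from the diagonal hyperplanes; see also \cite[Chapter~VIII]{Lan87}. Cherry and Eremenko \cite{CE11} gave an explicit lower bound for $2N+1$ hyperplanes in general position in $\PP^N$. The directions where $\kappa_X$ vanishes were found in \cite{EXZ26}. We determine $\kappa_X$ everywhere, for every arrangement, up to a bounded factor.

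\begin{defin}\label{def:K}
An \emph{ordered tree} on $\{1,\dots,q\}$ is a map $\pi$ defined on $\{2,\dots,q\}$ with $1\le\pi(i)<i$. Let $I(i)$ consist of $i$ and all indices sent to $i$ by an iterate of $\pi$.

Let $y\in(\C^*)^q$ and $\lambda\in\C^q$ satisfy $\sum y_i=\sum\lambda_iy_i=0$. Number the coordinates in any way such that $|y_1|\ge\dots\ge|y_q|$. For an ordered tree put
\[
s_i=\sum_{k\in I(i)}y_k,\qquad s_i'=\sum_{k\in I(i)}(\lambda_k-\lambda_i)y_k,\qquad d_i=|\lambda_i-\lambda_{\pi(i)}| ,
\]
and define
\begin{equation}\label{eq:K}
K(y,\lambda)=\min_\pi\ \max_{2\le i\le q}\left\{\frac{|s_i'|}{|y_i|}+\frac{d_i}{1+\log^+\dfrac{|y_{\pi(i)}|}{|s_i|+|s_i'|/d_i}}\right\}.
\end{equation}
The second term is zero if $d_i=0$ or $s_i=s_i'=0$.
\end{defin}

Let $h_1,\dots,h_p$ be pairwise non-proportional nonzero linear forms on $\C^{N+1}$. A \emph{circuit} is a relation $\sum\omega_jh_j=0$ whose support is nonempty and minimal. Up to constant factors there are finitely many circuits. Let $v$ be the tangent vector of the curve $[\xi+\zeta\eta]$ at $\zeta=0$, where no $h_j(\xi)$ is zero. Put
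\[
x_j=h_j(\xi),\qquad \lambda_j=h_j(\eta)/h_j(\xi),\qquad
K_\omega(v)=K\bigl((\omega_jx_j),(\lambda_j)\bigr),
\]
where in the last expression $j$ runs over the support of $\omega$.

\begin{thm}\label{thm:metric}
Let $X=\PP^N\setminus\{h_1\cdots h_p=0\}$. There is a constant $C_p$, depending only on $p$, such that for every point $[\xi]\in X$ and every tangent vector $v$ at this point
\[
C_p^{-1}\max_\omega K_\omega(v)\ \le\ \kappa_X([\xi];v)\ \le\ C_p\max_\omega K_\omega(v).
\]
The maximum is over all circuits, and is zero if there are none.
\end{thm}

No general position is assumed, and the estimate is uniform up to the hyperplanes and up to the locus where $\kappa_X$ degenerates. For $N+2$ hyperplanes in general position there is one circuit, so $\kappa_X$ is comparable to \eqref{eq:K} itself. For three points of $\PP^1$ we recover the familiar order $|dz|/(|z|\log(1/|z|))$ near a puncture.

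The lower bound comes from the following estimate for a single tuple of units (Proposition~\ref{prop:tree}). It also implies the partition theorem of \cite{EXZ26}.

\smallskip
\emph{The terms of a vanishing sum of units can be arranged in a tree such that, on a disk of fixed radius, the sum over each branch is exponentially small in terms of the logarithmic derivative of the quotient of the two terms at the joining edge.}
\smallskip

Both theorems are proved by one method. Given a sequence of disks whose logarithmic derivatives have size $M$, we consider holomorphic functions of size roughly $e^{o(M)}$ modulo those of size roughly $e^{-M}$. They generate a differential field, in which the algebra behind the theorems on entire curves can be carried out. The conclusions are estimates for holomorphic functions, and the maximum principle carries them across the exceptional disks. We then discard the fast part of the curve and repeat the argument at the next scale.

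Fields of asymptotic numbers of this kind go back to Robinson \cite{LR75}. The algebraic step is due to Kolchin \cite{Kol73} and Ax \cite{Ax71}. The analytic tools are those of Cartan, and our treatment of them follows \cite[Section~2]{EXZ26}. No theorem of \cite{EXZ26} or \cite{Yam26} is used. The method gives no numerical value for $C_p$, and it does not address Bloch's principle for arbitrary projective varieties, for which see \cite{McQ12}.

Section~\ref{sec:analytic} constructs the differential fields and Section~\ref{sec:algebra} collects the algebra. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:units} contains the estimate for sums of units, and Section~\ref{sec:metric} the proof of Theorem~\ref{thm:metric}. The corollaries are derived in Section~\ref{sec:applications}.

Throughout, $f_J=\sum_{j\in J}f_j$ and $\log^+t=\max\{0,\log t\}$. The letters $C$ and $c$ denote positive constants that may vary from one occurrence to the next.

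\section{Fields of moderate functions}\label{sec:analytic}

\noindent\textbf{Two classical estimates.}
The first is a version of Borel's growth lemma.

\begin{lem}\label{lem:borel}
Let $\mu$ be continuous and nondecreasing on $[a,b]$, and let $0<m\le\mu(a)$. There is $r\in[a,b)$ such that the numbers
\[
M=\mu(r),\qquad \delta=\frac{b-a}{2}\Bigl(1+\log\frac Mm\Bigr)^{-2}
\]
satisfy $r+\delta<b$ and $\mu(r+\delta)\le eM$.
\end{lem}

\begin{proof}
Let $r_0=a$, and let $\delta_i$ correspond to $r_i$. As long as $\mu(r_i+\delta_i)>e\mu(r_i)$, put $r_{i+1}=r_i+\delta_i$. Then $\mu(r_i)\ge e^im$, so $\sum\delta_i\le\frac{b-a}2\sum(1+i)^{-2}<b-a$. All points considered therefore lie in $[a,b)$. The process stops because $\mu$ is bounded.
\end{proof}

\begin{lem}\label{lem:two}
Let $g$ be holomorphic in $\D$ with $|g|\le e^L$. Suppose that $|g|\le e^{-\Lambda}$ on a disk $D(z_0,\rho)\subset\D$, where $L,\Lambda\ge0$ and $|z_0|\le1-\theta$. Then
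\[
\log|g(z)|\le L-\frac{\theta^2\Lambda}{8\log(2/\rho)}\qquad(|z|\le1-\theta).
\]
\end{lem}

\begin{proof}
The Green function of $\D$ with pole $z_0$ is at most $\log(2/\rho)$ on $|z-z_0|=\rho$, and at least $\theta^2/8$ on $|z|\le1-\theta$. Compare it with the nonnegative superharmonic function $L-\log|g|$ outside $D(z_0,\rho)$. Inside this disk the inequality is clear.
\end{proof}

\noindent\textbf{Moderate and negligible sequences.}
Fix a nonprincipal ultrafilter on the positive integers. When we work with sequences, numbers, disks and functions depend on $n$, and the index is usually omitted. A statement about them is meant to hold for all $n$ in some member of the ultrafilter, and limits are taken along the ultrafilter. Constants and exponents do not depend on $n$. Sequences of complex numbers, modulo the ultrafilter, form an algebraically closed field ${}^*\C$.

A \emph{scale} is a pair of sequences $(M,\delta)$ with
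\[
M\to\infty,\qquad (\log M)^{-C}\le\delta\le1/2 .
\]
A sequence $L\ge0$ is \emph{small} if $L\le\delta^kM$ for every $k$. Constants and $\log M$ are small. Sums of small sequences are small, and so are their products with $C\delta^{-k}$.

A number $u\in{}^*\C$ is \emph{moderate} if $\log^+|u|$ is small. It is \emph{negligible} if $|u|\le\exp(-\delta^kM)$ for some $k$. A number that is not negligible has a moderate inverse. Hence the moderate numbers form a valuation ring, whose maximal ideal consists of the negligible ones. Its residue field $\CC$ is algebraically closed and contains $\C$. A function is moderate or negligible on a set if its supremum norm there is.

Let $\Delta$ be a sequence of disks with radii $R\in[M^{-2},1]$. Write $\frac12\Delta$ and $\Delta^t$, $0<t\le1$, for the concentric disks of radii $R/2$ and $(1-t\delta)R$. Let $\RR(\Delta)$ be the ring of sequences of holomorphic functions on $\Delta$ that are moderate on $\Delta^t$ for each fixed $t$. Let $\NN(\Delta)$ consist of those among them that are negligible on $\frac12\Delta$.

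Lemma~\ref{lem:two}, applied in $\Delta^{t/2}$ with $\theta$ comparable to $\delta$, shows that elements of $\NN(\Delta)$ are negligible on every $\Delta^t$. By Cauchy's estimates, both the ring $\RR(\Delta)$ and its ideal $\NN(\Delta)$ are closed under differentiation.

\begin{lem}\label{lem:circle}
Let $g_1,\dots,g_s\in\RR(\Delta)\setminus\NN(\Delta)$, and let $I\subset[0,(1-t\delta)R]$ be an interval of length at least $c\delta R$. There are a small sequence $L$ and a circle concentric with $\Delta$, with radius in $I$, on which
\[
|g_i|\ge e^{-L},\qquad R\,|g_i'/g_i|\le L\log M\qquad(1\le i\le s).
\]
\end{lem}

\begin{proof}
We may assume that $\Delta=\D$. Choose a small $L_0\ge1$ such that each $g=g_i$ is bounded by $e^{L_0}$ on $\Delta^{t/4}$ and satisfies $|g(z_0)|\ge e^{-L_0}$ at some $z_0\in\frac12\Delta$. By the Poisson--Jensen formula, $g$ has at most $CL_0/\delta$ zeros in $\Delta^{t/2}$. Write $g=Bq$, where $B$ is the Blaschke product of $\Delta^{t/2}$ with these zeros. The harmonic function $L_0-\log|q|$ is nonnegative in $\Delta^{t/2}$ and is at most $2L_0$ at $z_0$. Harnack's inequality and the gradient estimate give
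\[
\log|q|\ge-CL_0/\delta,\qquad |q'/q|\le CL_0/\delta^2\qquad\text{on }\Delta^t .
\]

Let $u_1,\dots,u_\nu$ be the moduli of all these zeros, for all $i$. The sequence $\nu$ is small, and we may suppose that $\nu\ge1$. For $|z|=\rho\in I$,
\[
\log\frac1{|B|}\le\sum_j\log\frac2{|\rho-u_j|},\qquad
\left|\frac{B'}B\right|\le\sum_j\frac1{|\rho-u_j|}+\frac{C\nu}\delta .
\]
Remove from $I$ the points within $|I|/(4\nu)$ of some $u_j$. At least half of $I$ remains. On the remainder the two sums have mean values at most $C\nu/\delta$ and $C\nu\delta^{-1}\log(2\nu/\delta)$. At some radius both sums are at most three times their means. Since $\log(2\nu/\delta)\le C\log M$, this radius has the required properties.
\end{proof}

\begin{prop}\label{prop:field}
The ring $\RR(\Delta)/\NN(\Delta)$ is an integral domain. Its field of fractions $\KK(\Delta)$ is a differential field with field of constants $\CC$.

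Suppose that $\delta\log M$ is bounded and that $\Delta'\subset\Delta^1$ is a disk of radius at least $M^{-2}$. Then restriction defines an embedding $\KK(\Delta)\subset\KK(\Delta')$.
\end{prop}

\begin{proof}
If $g,h\notin\NN(\Delta)$, Lemma~\ref{lem:circle} provides a circle in $\frac12\Delta$ on which $1/g$ and $1/h$ are moderate. Thus $gh\notin\NN(\Delta)$.

Suppose that $h\notin\NN(\Delta)$ and $g'h-gh'\in\NN(\Delta)$. Choose a circle with radius in $[R/2,(1-\delta/2)R]$ on which $1/h$ is moderate. On this circle $(g/h)'$ is negligible, so $g/h$ differs negligibly from a moderate number $u$. By the maximum principle $g-uh\in\NN(\Delta)$. Hence the class of $g/h$ lies in $\CC$.

Finally, let $g\in\RR(\Delta)$ be negligible on $\frac12\Delta'$. Apply Lemma~\ref{lem:two} in $\Delta^{1/2}$. Here $\theta\ge c\delta$ and $\log(2/\rho)\le C\log M\le C/\delta$, so $g$ is negligible on $\Delta^1$. Therefore restriction is injective.
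\end{proof}

\section{Subgroups and logarithmic derivatives}\label{sec:algebra}

\noindent\textbf{The subgroup attached to a point.}
Let $\FF\supset\C$ be a differential field whose derivation vanishes on $\C$, and let $y\in A(\FF)$. The derivative of $y$ is a tangent vector at $y$. Translating it to the origin, we get the logarithmic derivative $\partial y\in V\otimes\FF$. The map $y\mapsto\partial y$ is additive and commutes with homomorphisms of semi-abelian varieties over $\C$. For a holomorphic map $y=\exp G$ it is $G'$.

We shall use Chow's rigidity theorem: over any algebraically closed extension of $\C$, a connected algebraic subgroup of $A$ is a semi-abelian subvariety defined over $\C$. The next lemma belongs to Kolchin's Galois theory \cite[Chapter~VI]{Kol73}. We prove it by the method of Ax \cite{Ax71}.

\begin{lem}\label{lem:ax}
Let $\C\subset\KK\subset\FF$ be differential fields, and suppose that $\KK$ and $\FF$ have the same algebraically closed field of constants. Let $y\in A(\FF)$ satisfy $\partial y\in V\otimes\KK$. Then there is a semi-abelian subvariety $T\subset A$ such that:
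\begin{enumerate}
\item every closed subset of $A$ that is defined over $\KK$ and contains $y$ also contains $y+T$;
\item the image of $\partial y$ in $\Lie(A/T)\otimes\KK$ equals $\partial a/m$ for some $a\in(A/T)(\KK)$ and some integer $m\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Pass to the algebraic closures $\overline\KK\subset\overline\FF$. This adds no constants. Let $Z$ be the Zariski closure of $y$ over $\overline\KK$. It is irreducible, so $Z-Z$ generates a connected algebraic subgroup $T$, and $Z$ lies in a coset of $T$. The image of $y$ in $A/T$ is then algebraic over $\KK$. The sum $a$ of its conjugates over $\KK$ satisfies (ii).

For (i) it suffices to prove $\dim Z\ge\dim T$. Choose invariant forms $\omega_1,\dots,\omega_s$ on $A$, defined over $\C$, which restrict to a basis of the invariant forms on $T$. Consider their values $\omega_j(y)$ in the module of differentials $\Omega_{\overline\FF/\overline\KK}$. The derivation preserves $\overline\KK$, so it acts on this module by the Lie derivative
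\[
\mathcal L(u\,dv)=u'\,dv+u\,d(v').
\]
The forms $\omega_j$ are closed, and therefore $\mathcal L\omega_j(y)=d\langle\omega_j,\partial y\rangle=0$.

Suppose that the $\omega_j(y)$ are linearly dependent over $\overline\FF$. Take a shortest relation $\sum c_j\omega_j(y)=0$, with one coefficient equal to $1$. Applying $\mathcal L$ gives a shorter relation, so all $c_j'=0$. Hence $c_j\in\KK$, and the invariant form $\sum c_j\omega_j$ vanishes on $Z$. An alternating sum map $Z^{2k}\to T$ is dominant for large $k$, so this form vanishes on $T$, which is impossible. Thus the $\omega_j(y)$ are independent and $\dim Z\ge s$.
\end{proof}

\noindent\textbf{The size of a logarithmic derivative.}
The following statement takes the place of Nevanlinna's lemma on the logarithmic derivative.

\begin{lem}\label{lem:lld}
Suppose that $\delta\log M$ is bounded and that the radius of $\Delta$ is bounded away from zero. Let $v\in V\otimes\RR(\Delta)$ have class $\partial a$ for some $a\in A(\KK(\Delta))$. Then $\sup_{\Delta^1}|v|$ is small.
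\end{lem}

\begin{proof}
The variety $A$ has a smooth compactification with normal crossing boundary on which the invariant forms are a frame of the logarithmic cotangent bundle; see \cite[Chapter~5]{NW14}. Near each point of the compactification this bundle also has a frame consisting of forms $d\log\phi$, with $\phi$ rational. By compactness there are rational functions $\phi_1,\dots,\phi_s$ on $A$ such that
\[
|v|\le C|u|,\qquad u=\bigl(\langle d\log\phi_i(x),v\rangle\bigr)_{i=1}^s ,
\]
for all $v\in V$ and all $x$ in the set $A^\circ$ where every $\phi_i$ is regular and nonzero.

The closure of the set of these pairs $(v,u)$ is an algebraic cone $\Gamma$ which meets $\{u=0\}$ only at the origin. By the Nullstellensatz there are an integer $m$ and homogeneous polynomials $Q_{ij}$ of degree $m-1$ such that the coordinates of $v$ satisfy
\begin{equation}\label{eq:integral}
v_j^m=\sum_iu_iQ_{ij}(u,v)\qquad\text{on }\Gamma .
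\end{equation}

Translating $a$ by a suitable point of $A(\C)$, we may assume that $a\in A^\circ(\KK(\Delta))$. Write $\phi_i(a)=g_i/h_i$ with $g_i,h_i\in\RR(\Delta)\setminus\NN(\Delta)$, and put $u_i=g_i'/g_i-h_i'/h_i$. Then \eqref{eq:integral} holds in $\KK(\Delta)$. Lemma~\ref{lem:circle} gives a circle between $\Delta^1$ and $\Delta^{1/2}$ on which all $1/g_i$ and $1/h_i$ are moderate and $\sup|u|$ is small. On this circle \eqref{eq:integral} holds up to a negligible error, so
\[
|v|^m\le C|u|(|u|+|v|)^{m-1}+1 .
\]
Hence $|v|\le C(|u|+1)$ there, and the maximum principle finishes the proof.
\end{proof}

\noindent\textbf{Limits of translates.}
Let $\OO\subset{}^*\C$ be either the ring of moderate numbers for some scale or the ring of bounded sequences. Let $\mathfrak m$ be its maximal ideal. A sequence $a$ in a compact subset of $A$ is a point of $A(\OO)$, so it has a reduction $\bar a\in A(\OO/\mathfrak m)$.

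\begin{lem}\label{lem:limit}
Let $X\subset A$ be a closed algebraic subset and $x$ a sequence in $A$. There is a closed algebraic subset $Y\subset A$, defined over $\OO/\mathfrak m$, such that for every sequence $a$ in a compact subset of $A$,
\[
\bar a\in Y\quad\Longleftrightarrow\quad\dist(x+a,X)\in\mathfrak m .
\]
\end{lem}

\begin{proof}
The translate $X-x$ is a subvariety of $A$ over ${}^*\C$. Let $Y$ be the special fiber of its schematic closure over $\OO$. Work in an affine open set containing $\lim a$. Near this point the distance is comparable to the distance between affine coordinates. So it suffices to show that $\bar a\in Y$ if and only if some $\OO$-point of $X-x$ has reduction $\bar a$. The condition is clearly sufficient.

Conversely, let $R$ be the affine coordinate ring of the closure, and let $\mathfrak n$ be the maximal ideal of $\bar a$. Choose a minimal prime $\mathfrak q\subset\mathfrak n$. Its elements are zero divisors and $R$ has no $\OO$-torsion, so $\mathfrak q\cap\OO=0$. A valuation ring of the fraction field of $R/\mathfrak q$ that dominates $(R/\mathfrak q)_{\mathfrak n}$ extends the valuation of ${}^*\C$. Over this extension $X-x$ has a point with reduction $\bar a$.

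Robinson's theorem \cite{Rob56} states that a finite system of polynomial equations and valuation inequalities over an algebraically closed, nontrivially valued field has a solution in that field if it has one in a valued extension. So the required point exists over ${}^*\C$.
\end{proof}

Take for $\OO$ the moderate numbers. Let $y:\Delta\to A$ be a sequence of holomorphic maps with values in a fixed compact subset of an affine open set. Its coordinates are bounded, so it defines a point of $A(\KK(\Delta))$. Lift finitely many equations of $Y$ to equations over $\OO$, and apply Lemma~\ref{lem:limit} to $y(z)$ for all sequences $z$ in $\frac12\Delta$. This gives
\begin{equation}\label{eq:criterion}
y\in Y(\KK(\Delta))\quad\Longleftrightarrow\quad
\dist(x+y(z),X)\text{ is negligible on }\tfrac12\Delta .
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Write $f=f(0)+\exp F$, where $F:\D\to V$ is holomorphic and $F(0)=0$. For a semi-abelian subvariety $S$, let $P_S$ be the orthogonal projection of $V$ onto $(\Lie S)^\perp$. We identify this space with $\Lie(A/S)$.

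Fix $r<1$. If $P_SF'$ is bounded on $D(r)$ for two subvarieties $S$, the same is true for the identity component of their intersection. So there is a smallest such subvariety $B(r)$. It increases with $r$, and hence equals a fixed $B$ for $r$ close to $1$. By Montel's theorem $P_BF$ converges locally uniformly in $\D$. This proves (i) along the ultrafilter and defines $g$.

Let $w$ be a sequence in a compact subset of $\D$, with limit $w_\infty$, and put $x=f(w)$. We shall prove that
\begin{equation}\label{eq:claim}
\dist(x+a,X)\to0\qquad\text{whenever }z\in\D,\ a\in A,\ \varpi(a)=g(z)-g(w_\infty).
\end{equation}
This is enough. Indeed, given a compact set of triples as in (ii), choose for each $n$ a triple where the distance is largest, and apply \eqref{eq:claim} to the limit triple. Since the distance to $X$ is a Lipschitz function, (ii) follows along the ultrafilter. An exhaustion by compact sets and a diagonal selection then produce the subsequence.

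Put $d=\dim A$. Choose $r<1$ with $|w|\le r$ and $B(r)=B$, and fix radii
\[
1>R_0>R_1>\dots>R_{d+1}>r .
\]
Choose $\varepsilon_0>0$ such that $\exp\{|v|\le\varepsilon_0\}$ lies in an affine open subset of $A$. For a semi-abelian subvariety $S$ define
\[
G_S=P_S\bigl(F-F(w)\bigr),\qquad \mu_S(s)=\max_{|z|\le s}|G_S'(z)| .
\]
Let $\rho_S$ be the largest $\rho\le R_{d+1}-r$ such that $|G_S|\le\varepsilon_0$ on $D(w,\rho)$. The curve $x+\exp G_S$ passes through $x$ and agrees with $f$ modulo $S$. We say that $S$ has property $(H_k)$ if
\begin{equation}\label{eq:H}
e^{\mu_S(R_k)}\sup_{z\in D(w,\rho_S/2)}\dist\bigl(x+b+\exp G_S(z),X\bigr)\longrightarrow0
\qquad\text{for every }b\in S .
\end{equation}
The trivial subgroup has property $(H_0)$, because then the distance is zero.

\begin{lem}\label{lem:step}
Suppose that $S$ has property $(H_k)$, where $k\le d$, and that $\mu_S(R_{k+1})\to\infty$. Then some semi-abelian subvariety $S'\supsetneq S$ has property $(H_{k+1})$.
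\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:borel} to $\mu_S$ on $[R_{k+1},R_k]$ with $m=1$. We obtain a radius $r'$ and a scale $(M,\delta)$ such that
\[
M=\mu_S(r'),\qquad \mu_S(r'+\delta)\le eM,\qquad r'+\delta<R_k,\qquad\delta\log M\to0 .
\]
Put $\Delta=D(r'+\delta)$ and $\Delta'=D(w,M^{-2})$. Then $\Delta'\subset D(r')\subset\Delta^1$. Since $\rho_S\ge\varepsilon_0/M$, we also have $\Delta'\subset D(w,\rho_S/2)$. By Proposition~\ref{prop:field}, the fields
\[
\KK=\KK(\Delta)\ \subset\ \FF=\KK(\Delta')
\]
have the same constants $\CC$. On $\Delta'$ we have $|G_S|\le1/M$, so $\exp G_S$ defines a point $y\in A(\FF)$. Its logarithmic derivative $G_S'$ is moderate on all of $\Delta$, and thus lies in $V\otimes\KK$. Let $T$ be given by Lemma~\ref{lem:ax}, and put $S'=S+T$.

\smallskip\noindent\emph{The new curve is slower.}
Part (ii) of Lemma~\ref{lem:ax} and Lemma~\ref{lem:lld}, applied to $A/T$, show that $\sup_{\Delta^1}|P_TG_S'|$ is small. Since $G_{S'}=P_{S'}P_TG_S$, we conclude that
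\begin{equation}\label{eq:slower}
\mu_{S'}(r')\ \text{is small}.
\end{equation}
As $\mu_S(r')=M$ is not small, $S'\ne S$.

\smallskip\noindent\emph{The new curve is close to $X$.}
Let $Y$ be the set of Lemma~\ref{lem:limit} for the present scale. We have $\mu_S(R_k)\ge M$, so the distances in \eqref{eq:H} are negligible. By \eqref{eq:criterion}, $y+b\in Y$ for all $b\in S(\C)$. The set $Y-b$ is defined over $\CC\subset\KK$, so part (i) of Lemma~\ref{lem:ax} gives $y+b+T\subset Y$. The complex points of $S$ are Zariski dense in $S$ over every extension field. Hence
\[
y+S'\subset Y .
\]
The map $G_{S'}-G_S$ takes its values in $\Lie S'$, so its exponential is a point of $S'(\FF)$. It follows that
\[
b+\exp G_{S'}\in Y(\FF)\qquad\text{for every }b\in S'(\C).
\]

Now $|G_{S'}|\le|G_S|$, so the disk $\Delta''=D(w,\rho_{S'})$ satisfies $\Delta'\subset\frac12\Delta''$. The map $b+\exp G_{S'}$ defines a point over $\KK(\Delta'')$, and this field embeds in $\FF$ by Proposition~\ref{prop:field}. So the point belongs to $Y(\KK(\Delta''))$. By \eqref{eq:criterion}, the distance $\dist(x+b+\exp G_{S'}(z),X)$ is negligible on $\frac12\Delta''$. By \eqref{eq:slower}, the number $\exp\mu_{S'}(R_{k+1})$ is moderate. Their product tends to zero, which is $(H_{k+1})$.
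\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each application of Lemma~\ref{lem:step} increases the dimension. After at most $d$ steps we reach a subvariety $S$ with property $(H_k)$ for which $\mu_S(R_{k+1})$ is bounded. Then $S\supset B(r)=B$, the radius $\rho_S$ is bounded away from zero, and $G_S$ converges near $w_\infty$ to a map $G$.

By Lemma~\ref{lem:limit} for the ring of bounded sequences, the set
\[
Y_\infty=\{a\in A:\ \dist(x+a,X)\to0\}
\]
is algebraic. Property $(H_k)$ shows that it contains $S+\exp G(z)$ for all $z$ near $w_\infty$. This coset contains $\varpi^{-1}(g(z)-g(w_\infty))$. The pairs $(z,a)$ in \eqref{eq:claim} form a connected complex manifold, and we have shown that $a\in Y_\infty$ on a nonempty open part of it. The identity theorem now gives \eqref{eq:claim}.
\end{proof}

\section{Sums of units}\label{sec:units}

For a unit $f_j$ write $\ell_j=f_j'/f_j$. Theorem~\ref{thm:metric} requires an exponent that is linear in the size of the $\ell_j$. We obtain it from a scale in which $\delta$ may stay bounded away from zero.

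\begin{lem}\label{lem:split}
For $p\ge2$ and $\Theta\ge1$ there is $\varepsilon_0\in(0,1)$ with the following property. Let $f_1\equiv1,f_2,\dots,f_p$ be units on $\D$ with zero sum and $|f_j(0)|\le\Theta$. Then one of the following holds:
\begin{enumerate}
\item $|\ell_j|\le1/\varepsilon_0$ on $D(\varepsilon_0)$ for all $j$;
\item there are $r\in[\varepsilon_0,1)$, $T\ge1$ and a nonempty $J\subset\{2,\dots,p\}$ such that $|f_J|\le e^{-10T}$ and $r|\ell_j|\le T$ on $D(r)$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose not, and take a sequence of counterexamples with $\varepsilon_0\to0$. Put
\[
\mu(s)=\max_j\max_{|z|\le s}|\ell_j(z)|,\qquad m=\mu(1/4).
\]
Then $m\to\infty$. Lemma~\ref{lem:borel} on $[1/4,1/2]$, with this $m$, gives a radius $r'$ and a scale $(M,\delta)$ with $M=\mu(r')$. By the form of $\delta$, for each $k$ there is $c_k>0$ such that
\begin{equation}\label{eq:ck}
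\delta^kM\ge c_km .
\end{equation}
Let $\Delta=D(r'+\delta)$, and write $\RR,\NN,\KK$ for the corresponding objects. The functions $\ell_j$ belong to $\RR$. Put $x_j=f_j(0)$ and $g_j=f_j/x_j$. Then $|g_j(z)|\le e^{m|z|}$ for $|z|\le1/4$.

\smallskip\noindent\emph{Approximate relations.}
Let $\mathcal P$ be the set of $a\in\RR^p$ such that $\sum a_jg_j$ is negligible on $D(\eta)$ for some fixed $\eta\in(0,1/8]$. It is an $\RR$-module, and it is closed under the map
\[
\nabla a=(a_j'+\ell_ja_j)_{j=1}^p .
\]
It contains $\NN^p$: if $|a_j|\le\exp(-\delta^kM)$, use \eqref{eq:ck} and take $\eta<c_k/2$. Moreover, if $h\in\RR\setminus\NN$ and $ha\in\mathcal P$, then $a\in\mathcal P$. To see this, divide by $h$ on a circle in $\eta/2\le|z|<\eta$ given by Lemma~\ref{lem:circle}, and use the maximum principle.

Consequently $\mathcal P$ spans a $\nabla$-invariant subspace $E\subset\KK^p$, and every vector of $\RR^p$ whose class is in $E$ belongs to $\mathcal P$. The constant vector $(x_j)$ lies in $E$.

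Write $i\sim j$ if $\ell_i-\ell_j=h'/h$ for some nonzero $h\in\KK$. This is an equivalence relation. Let $a\in E$ be a nonzero vector of minimal support, normalized by $a_i=1$. Then $\nabla a-\ell_ia$ has smaller support and must vanish. So $a_j'/a_j=\ell_i-\ell_j$ on the support of $a$, and the support lies in one equivalence class.

Vectors of minimal support span $E$. Hence $E$ is the direct sum of its parts supported in the classes, and the restriction of $(x_j)$ to a class $J$ lies in $E$. By \eqref{eq:ck}, there are constants $c,\eta>0$ such that
\begin{equation}\label{eq:classsum}
|f_J|\le e^{-cm}\quad\text{on }D(\eta)\qquad\text{for every class }J .
\end{equation}

\smallskip\noindent\emph{There is more than one class.}
Suppose that $j\sim1$. Then $\ell_j=P'/P-Q'/Q$ in $\KK$ for some $P,Q\in\RR\setminus\NN$. Choose a circle between $\Delta^1$ and $\Delta^{1/2}$ on which $1/P$ and $1/Q$ are moderate. Its radius is at least $r'+\delta/2$. On it the logarithmic derivative of $g_jQ/P$ is negligible, so the oscillation of $\log|g_j|$ on the circle is small. By the gradient estimate for harmonic functions, $\max_{|z|\le r'}|\ell_j|$ is small. This cannot hold for all $j$, because $\mu(r')=M$.

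So some class $J$ omits the index $1$. By \eqref{eq:classsum}, alternative (ii) holds with the fixed radius $r=\min\{\eta,c/10\}$ and $T=rm$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:tree}
For $p\ge2$ and $\Theta\ge1$ there is $\varepsilon\in(0,1/2)$ with the following property. Let $f_1,\dots,f_p$ be units on $\D$ with zero sum. Put $x_j=f_j(0)$, and suppose that $|x_k|\le\Theta|x_i|$ for $i<k$. Then there is an ordered tree $\pi$ such that, for $2\le i\le p$,
\begin{equation}\label{eq:tree}
\left|\frac{f_{I(i)}}{f_i}\right|\le\frac1\varepsilon\min\left\{1,\ \left|\frac{x_{\pi(i)}}{x_i}\right|e^{-\varepsilon D_i}\right\}
\quad\text{on }D(\varepsilon),
\qquad D_i=\sup_{D(\varepsilon)}|\ell_i-\ell_{\pi(i)}| .
\end{equation}
\end{prop}

\begin{proof}
The conclusion becomes weaker when $\varepsilon$ decreases, and it is unaffected by multiplying all $f_j$ by one unit. We assume $f_1\equiv1$ and use induction on $p$, for all $\Theta$ at once.

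Apply Lemma~\ref{lem:split}. In case (i), take $\pi(i)=1$ for all $i$. The left side of \eqref{eq:tree} equals $1$, and any sufficiently small $\varepsilon$ will do. This case includes $p=2$.

In case (ii), replace $f(z)$ by $f(rz)$. This costs only a factor $r\ge\varepsilon_0$ in $\varepsilon$. Now $|\ell_k|\le T$ and $|f_J|\le e^{-10T}$ on $\D$. Let $j=\min J$. If $|x_j|\le e^{-5T}$, replace $J$ by $\{j\}$. Otherwise $|f_j|\ge e^{-6T}$ on $\D$. In both cases
\begin{equation}\label{eq:absorb}
|f_J|\le e^{-4T},\qquad\text{and either }J=\{j\}\text{ or }|f_J/f_j|\le e^{-4T}.
\end{equation}

Replace $f_1$ by $f_1+f_J$ and, if $J\ne\{j\}$, replace $f_j$ by $f_j-f_J$. Each of these functions is multiplied by $1+u$ with $|u|\le1/2$. It remains a unit, and its logarithmic derivative changes by at most $2$ on $D(1/2)$. The functions with indices outside $J$ now have zero sum, and so do those with indices in $J$ when $J\ne\{j\}$. The induction hypothesis, with $2\Theta$ in place of $\Theta$, gives ordered trees on these two sets, with roots $1$ and $j$. If $J=\{j\}$, the second tree is a single vertex. Join the trees by setting $\pi(j)=1$.

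For $i\ne1,j$ the set $I(i)$ contains neither root, so the left side of \eqref{eq:tree} is the same for the original and the modified functions. The right side changes by a bounded factor. Thus \eqref{eq:tree} holds for the original functions, with a smaller $\varepsilon$.

For $i=j$ we have $I(j)=J$ and $D_j\le T$. By \eqref{eq:absorb}, $|f_J/f_j|\le1$ and $|f_J/f_j|\le e^{-3T}/|x_j|$. This gives \eqref{eq:tree} for the new edge.
\end{proof}

\noindent\textbf{The partition theorem.}
The modified Cartan conjecture, first proved in \cite{EXZ26}, can be read off from \eqref{eq:tree}. Given a sequence \eqref{eq:sum}, pass to a subsequence for which the order of the $|x_j|$ and the tree are fixed, and each $q_i=f_{I(i)}/f_i$ converges in $D(\varepsilon)$. Delete the edges with $q_i\to0$.

On a remaining edge the minimum in \eqref{eq:tree} stays bounded away from zero, so $f_i/f_{\pi(i)}$ is bounded on $D(\varepsilon)$. On a deleted edge, the geometric mean of $|q_i|$ and the second bound in \eqref{eq:tree} gives
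\[
|f_{I(i)}/f_{\pi(i)}|\le(|q_i|/\varepsilon)^{1/2}\to0\quad\text{on }D(\varepsilon/2).
\]
The sum over a component is a signed sum of the $f_{I(i)}$ over the adjacent deleted edges. So the components are $C$-classes on $D(\varepsilon/2)$.

\section{Proof of Theorem~\ref{thm:metric}}\label{sec:metric}

All constants in this section depend only on $p$. The expression \eqref{eq:K} does not change when $y$ is multiplied by a constant or a constant is added to all $\lambda_i$. It is multiplied by $|t|$ when $\lambda$ is multiplied by $t$.

\medskip\noindent\textbf{The lower bound.}
Suppose that $v$ is the derivative at $0$ of a holomorphic map $\D\to X$. Lift this map to $\Xi:\D\to\C^{N+1}$ with $\Xi(0)=\xi$ and $\Xi'(0)=\eta$. For a circuit $\omega$, the functions $f_j=\omega_jh_j(\Xi)$, with $j$ in its support, are units with zero sum. Renumber them as in Definition~\ref{def:K} and apply Proposition~\ref{prop:tree} with $\Theta=1$.

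At the origin, $f_{I(i)}/f_i$ has value $s_i/y_i$ and derivative $s_i'/y_i$. Since $D_i\ge d_i$, Cauchy's estimate gives
\[
|s_i|+|s_i'|\le2\varepsilon^{-2}\min\{|y_i|,\ |y_{\pi(i)}|e^{-\varepsilon d_i}\}.
\]
So the first term in \eqref{eq:K} is bounded. The second is at most $1$ if $d_i\le1$. If $d_i>1$, its denominator is at least $\max\{1,\varepsilon d_i-C\}$. Hence $K_\omega(v)\le C$. By homogeneity, $K_\omega\le C\kappa_X$.

\medskip\noindent\textbf{Distance to a subspace.}
Let $L\subset\C^p$ be the image of $(h_1,\dots,h_p)$. The choice of a maximal minor in the next proof is a device also used in \cite[Section~3]{EXZ26}.

\begin{lem}\label{lem:circuits}
Let $W_1,\dots,W_p>0$ and $u\in\C^p$. Suppose that $|\sum\omega_ju_j|\le\max_j|\omega_j|W_j$ for every circuit $\omega$. Then there is $e\in\C^p$ with $u+e\in L$ and $|e_j|\le W_j$ for all $j$.
\end{lem}

\begin{proof}
Among the sets $\beta$ of $\dim L$ coordinates, choose one for which the modulus of the determinant of $(x_j/W_j)_{j\in\beta}$ on $L$ is largest. For $i\notin\beta$ we have $h_i=\sum_{j\in\beta}c_{ij}h_j$. This relation is a circuit, and $|c_{ij}|W_j\le W_i$ by Cramer's rule. Let $u+e$ be the vector of $L$ that agrees with $u$ on $\beta$. Then $|e_i|=|u_i-\sum c_{ij}u_j|\le W_i$.
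\end{proof}

\noindent\textbf{The upper bound.}
By homogeneity it suffices to assume that $K_\omega(v)\le1$ for all circuits, and to construct a map $D(c)\to X$ with derivative $v$ at the origin. Note that $x=(x_j)$ and $(\lambda_jx_j)$ belong to $L$. We shall correct the curve $(x_je^{\lambda_j\zeta})$ so that it lies in $L$.

\smallskip\noindent\emph{Clusters.}
For $t\ge0$, join the indices $i$ and $j$ when $|\lambda_i-\lambda_j|\le t$. A \emph{cluster} is a connected component of this graph for some $t$. Two clusters are either nested or disjoint, so there are fewer than $2p$ of them. The minimal clusters are the level sets of $j\mapsto\lambda_j$. In each cluster $J$ choose one of the numbers $\lambda_j$, and call it $\mu_J$.

For a cluster $J\ne\{1,\dots,p\}$, let $J^+$ be the smallest cluster that strictly contains it, and put
\[
\gamma_J=\min_{i\in J,\,k\notin J}|\lambda_i-\lambda_k|,\qquad
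\rho_{J,j}=\gamma_J+\min_{i\in J}|\lambda_j-\lambda_i|\quad(1\le j\le p).
\]
The cluster $J^+$ is a component for $t=\gamma_J$. So the numbers $\lambda_i$, $i\in J^+$, form a set of diameter at most $p\gamma_J$, and
\begin{equation}\label{eq:rho}
|\lambda_j-\mu_J|,\quad|\lambda_j-\mu_{J^+}|,\quad|\mu_J-\mu_{J^+}|\ \le\ p\,\rho_{J,j}.
\end{equation}

\smallskip\noindent\emph{Sums over a cluster.}
Fix a circuit $\omega$, put $y_j=\omega_jx_j$, and take a tree on its support that realizes the minimum in \eqref{eq:K}. We claim that
\begin{equation}\label{eq:edge}
|s_i|+|s_i'|\le C|y_{\pi(i)}|e^{-d_i/2}.
\end{equation}
If $d_i\le1$, this follows from $|s_i|\le p|y_i|$, $|s_i'|\le|y_i|$ and $|y_i|\le|y_{\pi(i)}|$. If $d_i>1$, the bound on the second term of \eqref{eq:K} gives $|s_i|+|s_i'|/d_i\le e^{1-d_i}|y_{\pi(i)}|$, which implies \eqref{eq:edge}.

Each $y_i$ equals $s_i$ minus the sum of the $s_k$ with $\pi(k)=i$, where $s_i=0$ for the root. The same holds for $\lambda_iy_i$, with $s_i'+\lambda_is_i$ in place of $s_i$. Therefore
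\[
\sum_{j\in J}y_j=\sum\pm s_i,\qquad
\sum_{j\in J}(\lambda_j-\mu_J)y_j=\sum\pm\bigl(s_i'+(\lambda_i-\mu_J)s_i\bigr),
\]
where the sums on the right run over the edges $\{i,\pi(i)\}$ with exactly one end in $J$. For such an edge,
\[
d_i\ge\gamma_J,\qquad\rho_{J,\pi(i)}\le2d_i,\qquad|\lambda_i-\mu_J|\le(p+1)d_i .
\]
By \eqref{eq:edge}, both sums are at most $C\max_j|\omega_jx_j|e^{-\rho_{J,j}/8}$ in modulus.

Let $u_J$ and $u_J'$ be the vectors with coordinates $x_j$ and $(\lambda_j-\mu_J)x_j$ for $j\in J$, and zero elsewhere. Lemma~\ref{lem:circuits} gives vectors $e_J,e_J'$ such that
\begin{equation}\label{eq:errors}
u_J+e_J\in L,\qquad u_J'+e_J'\in L,\qquad
|e_{J,j}|+|e'_{J,j}|\le C|x_j|e^{-\rho_{J,j}/8}.
\end{equation}

\smallskip\noindent\emph{The disk.}
Put $E_J(\lambda)=e^{\mu_J\zeta}(1+(\lambda-\mu_J)\zeta)$. Then $E_J(\lambda)-E_{J^+}(\lambda)=\alpha_J+(\lambda-\mu_J)\beta_J$, where
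\[
\alpha_J=e^{\mu_J\zeta}-e^{\mu_{J^+}\zeta}\bigl(1+(\mu_J-\mu_{J^+})\zeta\bigr),\qquad
\beta_J=\zeta\bigl(e^{\mu_J\zeta}-e^{\mu_{J^+}\zeta}\bigr).
\]
Both functions vanish to the second order at $\zeta=0$. For the minimal cluster containing $j$ we have $E_J(\lambda_j)=e^{\lambda_j\zeta}$. Let $\mu$ be the number chosen in the full cluster. Summing along the chain of clusters that contain $j$, we obtain
\[
(x_je^{\lambda_j\zeta})_j=e^{\mu\zeta}\bigl(x_j+\zeta(\lambda_j-\mu)x_j\bigr)_j+\sum_J(\alpha_Ju_J+\beta_Ju_J'),
\]
where $J$ runs over the proper clusters. The first term on the right lies in $L$. By \eqref{eq:errors}, the map
\[
f(\zeta)=(x_je^{\lambda_j\zeta})_j+\sum_J(\alpha_Je_J+\beta_Je_J')
\]
takes its values in $L$. It satisfies $f_j(0)=x_j$ and $f_j'(0)=\lambda_jx_j$. For $|\zeta|\le1/(16p)$, the inequalities \eqref{eq:rho} and \eqref{eq:errors} give
\[
\left|\frac{f_j(\zeta)}{x_je^{\lambda_j\zeta}}-1\right|\le C\sum_J(1+\rho_{J,j})e^{-\rho_{J,j}/16}\le C .
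\]
The left side vanishes at the origin. By Schwarz's lemma, no $f_j$ has a zero in $D(c)$.

Finally, lift $f$ to $\C^{N+1}$ by a linear right inverse of $(h_1,\dots,h_p)$. Adding an affine map with values in the common kernel of the $h_j$, we make the value and derivative at the origin equal to $\xi$ and $\eta$. This gives the required map $D(c)\to X$, and Theorem~\ref{thm:metric} is proved.\qed

\section{Zero directions and $C$-classes}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:zero}]
Let $Z$ be the set of pairs $(x,v)$ with $x+\exp(\C v)\subset X$. Clearly $\kappa_X$ vanishes on $Z$. Regard $v$ as an invariant vector field. Then $Z$ is defined by the equations $(v^kP)(x)=0$, where $k\ge0$ and $P$ runs over local equations of $X$. So it is a closed algebraic set.

It remains to show that if $(x_n,v_n)\to(x,v)$ and $\kappa_X(x_n;v_n)\to0$, then $(x,v)\in Z$. Choose disks $f_n$ in $X$ with $f_n(0)=x_n$, $f_n'(0)=t_nv_n$ and $t_n\to\infty$, and apply Theorem~\ref{thm:main}. By (i), the images of $t_nv_n$ in $\Lie(A/B)$ are bounded, so $v\in\Lie B$. By (ii) at $z=w=0$, we have $x+B\subset X$. Hence $x+\exp(\C v)\subset X$.
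\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cartan}]
Apply Theorem~\ref{thm:main} to the hyperplane $\sum x_j=0$ in the torus $A=(\C^*)^p/\C^*$, written multiplicatively. Call $j$ and $k$ equivalent if the character $x_j/x_k$ is trivial on $B$. By (i), the quotient $f_{j,n}/f_{k,n}$, divided by its value at the origin, then converges in $\D$ to a unit $g_{jk}$.

Pass to a further subsequence so that each equivalence class $J$ is of one of two kinds. Either $|f_{j,n}|/\max_i|f_{i,n}|\to0$ locally uniformly for all $j\in J$, or there are $k\in J$ and points $w_n\to w\in\D$ such that
\[
f_{j,n}(w_n)/f_{k,n}(w_n)\longrightarrow y_j\in\C\qquad(1\le j\le p).
\]
We show that a class of the second kind is a $C$-class on $\D$. For $j\in J$ the quotient $f_{j,n}/f_{k,n}$ converges locally uniformly to $y_jg_{jk}/g_{jk}(w)$.

Fix $z\in\D$ and $a\in A$ with $\varpi(a)=g(z)/g(w)$. By (ii), $\sum_jb_ja_jy_j=0$ for every $b\in B$. Different classes give different characters $b_j/b_k$ of $B$, and distinct characters are linearly independent. So $\sum_{j\in J}a_jy_j=0$. For $j\in J$ we have $a_j/a_k=g_{jk}(z)/g_{jk}(w)$. Therefore the limit of $\sum_{j\in J}f_{j,n}/f_{k,n}$ vanishes at $z$. Since $z$ was arbitrary, $J$ is a $C$-class.
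\end{proof}

\begin{thebibliography}{Ere96b}

\bibitem[Ax71]{Ax71}
J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem[Blo26]{Blo26}
A.~Bloch, \emph{Sur les syst\`emes de fonctions holomorphes \`a vari\'et\'es lin\'eaires lacunaires}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{43} (1926), 309--362.

\bibitem[Blo26b]{Blo26b}
A.~Bloch, \emph{Sur les syst\`emes de fonctions uniformes satisfaisant \`a l'\'equation d'une vari\'et\'e alg\'ebrique dont l'irr\'egularit\'e d\'epasse la dimension}, J. Math. Pures Appl. \textbf{5} (1926), 19--66.

\bibitem[Bor97]{Bor97}
\'E.~Borel, \emph{Sur les z\'eros des fonctions enti\`eres}, Acta Math. \textbf{20} (1897), 357--396.

\bibitem[Car28]{Car28}
H.~Cartan, \emph{Sur les syst\`emes de fonctions holomorphes \`a vari\'et\'es lin\'eaires lacunaires et leurs applications}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{45} (1928), 255--346.

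\bibitem[CE11]{CE11}
W.~Cherry and A.~Eremenko, \emph{Landau's theorem for holomorphic curves in projective space and the Kobayashi metric on hyperplane complements}, Pure Appl. Math. Q. \textbf{7} (2011), 199--221.

\bibitem[Ere96a]{Ere96a}
A.~Eremenko, \emph{A counterexample to Cartan's conjecture on holomorphic curves omitting hyperplanes}, Proc. Amer. Math. Soc. \textbf{124} (1996), 3097--3100.

\bibitem[Ere96b]{Ere96b}
A.~Eremenko, \emph{Holomorphic curves omitting five planes in projective space}, Amer. J. Math. \textbf{118} (1996), 1141--1151.

\bibitem[EXZ26]{EXZ26}
A.~Eremenko, Z.~Xu and T.~Zhang, \emph{The modified Cartan conjecture}, arXiv:2609.23674 (2026).

\bibitem[KK73]{KK73}
P.~Kiernan and S.~Kobayashi, \emph{Holomorphic mappings into projective space with lacunary hyperplanes}, Nagoya Math. J. \textbf{50} (1973), 199--216.

\bibitem[Kol73]{Kol73}
E.~R.~Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, New York, 1973.

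\bibitem[Lan87]{Lan87}
S.~Lang, \emph{Introduction to complex hyperbolic spaces}, Springer, New York, 1987.

\bibitem[LR75]{LR75}
A.~H.~Lightstone and A.~Robinson, \emph{Nonarchimedean fields and asymptotic expansions}, North-Holland, Amsterdam, 1975.

\bibitem[McQ12]{McQ12}
M.~McQuillan, \emph{The Bloch principle}, arXiv:1209.5402 (2012).

\bibitem[Nog81]{Nog81}
J.~Noguchi, \emph{Lemma on logarithmic derivatives and holomorphic curves in algebraic varieties}, Nagoya Math. J. \textbf{83} (1981), 213--233.

\bibitem[NW14]{NW14}
J.~Noguchi and J.~Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Springer, Tokyo, 2014.

\bibitem[Rob56]{Rob56}
A.~Robinson, \emph{Complete theories}, North-Holland, Amsterdam, 1956.

\bibitem[Roy71]{Roy71}
H.~L.~Royden, \emph{Remarks on the Kobayashi metric}, in \emph{Several complex variables, II}, Lecture Notes in Math., vol.~185, Springer, Berlin, 1971, pp.~125--137.

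\bibitem[Yam19]{Yam19}
K.~Yamanoi, \emph{Pseudo Kobayashi hyperbolicity of subvarieties of general type on abelian varieties}, Tohoku Math. J. (2) \textbf{71} (2019), 259--298.

\bibitem[Yam26]{Yam26}
K.~Yamanoi, \emph{Bloch's principle for holomorphic maps into subvarieties of semi-abelian varieties}, Publ. Res. Inst. Math. Sci. \textbf{62} (2026), 455--628; arXiv:2304.05715.

\end{thebibliography}
\end{document}
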